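# Spiked eigenvalues in high-dimensional cointegration analysis: phase transition and Tracy–Widom law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the eigenvalues behind Johansen's cointegration test for a Gaussian VAR($k$) whose dimension is proportional to the sample size and whose coefficient matrices have bounded rank. We show that (1) a cointegrating relation produces an outlier exactly when its population canonical correlation exceeds an explicit threshold, and we locate the outlier; (2) the largest remaining eigenvalues converge to the Airy$_1$ point process, so the classical maximum-eigenvalue statistic has a Tracy–Widom limit. We also prove the conjecture of Bykhovskaya and Gorin that short-run dynamics of bounded rank do not change the null limit of their modified test. As an application, we determine which rank sequential testing recovers.

## 1 Introduction

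The standard way to count stationary combinations of nonstationary series is the likelihood ratio procedure of Johansen (1991, 1995). It uses the squared sample canonical correlations between differences and lagged levels. When the dimension $N$ is fixed and the sample size $T$ grows, one such eigenvalue stays positive for each cointegrating relation and the others vanish. When $N$ is comparable to $T$ they no longer vanish, and the usual critical values are invalid.

Onatski and Wang (2018) proved that the empirical distribution of the eigenvalues converges to a Wachter law, and Onatski and Wang (2019) obtained the limits of the extreme eigenvalues for random walks. Bykhovskaya and Gorin (2022, 2025) modified the procedure by detrending and by reading lags cyclically. They proved an Airy$_1$ limit for the modified eigenvalues when the data are a pure random walk with drift. To our knowledge, three questions have remained open.

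1. How strong must a cointegrating relation be to produce an outlier, and where does the outlier lie? The corresponding theory for canonical correlations (Bao, Hu, Pan and Zhou, 2019) requires independent observations.
2. Does the Airy$_1$ limit hold under the actual null hypothesis, which permits short-run dynamics? Bykhovskaya and Gorin (2025) conjecture that it does when these dynamics are stable and of bounded rank.
3. Does it hold for Johansen's own statistic, and when the cointegration rank is positive?

This paper answers all three for Gaussian innovations and coefficients of bounded rank, using Johansen's specification with a restricted trend.

Our starting point is the treatment of spiked autocovariance matrices by Bi, Han, Nie and Yang (2022). They rotate the signal into a few coordinates and eliminate the noise coordinates by a Schur complement. They then use concentration of bilinear forms, given the noise, to obtain an implicit equation for each spike. This method builds on Bai and Yao (2008) and Li, Wang and Yao (2017), and related arguments at the spectral edge appear in Benaych-Georges, Guionnet and Maida (2011). We apply it twice: once to the cointegrating relations, and once to the boundary of the sample, which we treat as an additional series.

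The main difficulty is that differences and levels are built from the same innovations, so the relevant bilinear forms are hard to evaluate. We borrow from Bykhovskaya and Gorin the device of replacing the lag operator by a Haar orthogonal matrix, which for random walks gives an exact Jacobi law. Our new observation is that a mild reweighting of Haar measure makes the general model exactly solvable too. The model parameters then affect the eigenvalues only through finitely many correlations.

Section 2 describes the model and collects preliminaries. Section 3 states the results and the strategy of the proof, and Section 4 applies them to rank selection. The proofs are in Appendices A to D.

## 2 Model Setting

Let $X_t\in\mathbb R^N$ satisfy

$$
\Delta X_t=\mu+\Pi X_{t-1}+\sum_{i=1}^{k-1}\Gamma_i\Delta X_{t-i}+\varepsilon_t,\qquad t=1,\dots,T. \tag{2.1}
$$

Put $\Gamma(z)=I-\sum_i\Gamma_iz^i$ and $A(z)=(1-z)\Gamma(z)-\Pi z$.

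Regress both $\Delta X_t$ and $(X_{t-1}',t)'$ on $\Delta X_{t-1},\dots,\Delta X_{t-k+1}$ and a constant, over $t=k+1,\dots,T$. The squared sample canonical correlations between the two sets of residuals are the *classical eigenvalues* $\lambda_1^{\rm J}\ge\dots\ge\lambda_N^{\rm J}$.

The *modified eigenvalues* $\lambda_i^{\rm BG}$ use $t=1,\dots,T$, read lags modulo $T$, and replace $(X_{t-1}',t)'$ by $X_{t-1}-\frac{t-1}{T}(X_T-X_0)$.

### 2.1 Assumptions

**Assumption 1.** The integers $k\ge1$ and $r\ge0$ are fixed, $N\to\infty$, and for some constant $C_0$:

- (a) $k+1+C_0^{-1}\le T/N\le C_0$.
- (b) The $\varepsilon_t$ are i.i.d. $\mathcal N(0,\Lambda)$, with $\|\Lambda\|,\|\Lambda^{-1}\|\le C_0$.
- (c) $\Pi$ has rank $r$, and $\|\Pi\|$, $\|\Gamma_i\|$ and $\operatorname{rank}\Gamma_i$ are at most $C_0$.
- (d) $\det A(z)=(1-z)^{N-r}\chi(z)$, where $\chi$ has no zero in $|z|\le1+C_0^{-1}$.
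- (e) The initial values are deterministic. The vectors $\Gamma_j\mu$ and $\Gamma_j\Delta X_{1-i}$ for $1\le i,j<k$, and $\Pi\mu$ and $\Pi X_{1-i}$ for $1\le i\le k$, have norm at most $C_0$.

Part (d) is the usual I(1) condition, made uniform. All parameters may depend on $N$.

Write $\Pi=\alpha\beta'$ with $N\times r$ factors. Let $\rho_1^2\ge\dots\ge\rho_r^2$ be the squared partial canonical correlations between $\Delta X_t$ and $\beta'X_{t-1}$ given the $k-1$ lagged differences, in the stationary regime. Set $\rho_i=0$ for $i>r$.

### 2.2 Notations and Preliminaries

Constants $c,C>0$ may change from line to line, and "w.h.p." means with probability tending to one. The numbers of positive and negative eigenvalues of a symmetric matrix are $n_+$ and $n_-$. Define

$$
q=\frac TN-k,\qquad
\lambda_\pm=\frac{\big(\sqrt{2(q+1)}\pm\sqrt q\big)^2}{(q+2)^2},\qquad
\kappa=\left(\frac{(q+2)\sqrt{\lambda_+-\lambda_-}}{2\lambda_+(1-\lambda_+)}\right)^{2/3}.
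$$

The Wachter density on $[\lambda_-,\lambda_+]$ is

$$
f_q(x)=\frac{(q+2)\sqrt{(\lambda_+-x)(x-\lambda_-)}}{2\pi x(1-x)}.
$$

**Canonical form.** Both sets of eigenvalues are invariant under invertible linear maps of $X_t$. We therefore take $\Lambda=I$ and rotate the row and column spaces of $\Pi$ and all $\Gamma_i$ into the first $d$ coordinates, with $d$ fixed. The remaining coordinates are independent random walks with drift.

Choose $[\beta,\beta_\perp]$ orthogonal and equal to the identity on those remaining coordinates. Then $\xi_t=(\beta'X_t,\beta_\perp'\Delta X_t)$ is a stable autoregression with lag polynomial

$$
B(z)=\sum_{j=0}^kB_jz^j=[A(z)\beta,\ \Gamma(z)\beta_\perp],\qquad \det B(z)=\pm\chi(z).
$$

The transfer function of $\Delta X_t$ is

$$
\Psi(z)=\sum_{j\ge0}\Psi_jz^j=[(1-z)\beta,\ \beta_\perp]B(z)^{-1}.
$$

The coefficients of $B^{-1}$ and $\Psi$ decay geometrically, uniformly in $N$. Passing to subsequences, we assume in the proofs that $q$ and the $d\times d$ blocks of these matrices converge.

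**Cyclic eigenvalues.** Let $n=T-1$. Identify $\mathbb R^n$ with the mean-zero vectors in $\mathbb R^T$, and let $L$ be the cyclic lag operator on this space. It has no eigenvalue $1$ and belongs to $-SO(n)$.

For any orthogonal $O$ without eigenvalue $1$, and any $U\in\mathbb R^{n\times N}$, put

$$
\mathcal C=O(I-O)^{-1},\qquad \mathbf Z=[OU,\dots,O^{k-1}U],\qquad \mathbf U=[U,\mathbf Z],\qquad \mathbf V=\mathcal C\mathbf U .
$$

Denote the column spaces of $\mathbf Z,\mathbf U,\mathbf V$ by $\mathcal Z,\mathcal U,\mathcal V$. Direct calculation gives

$$
\mathcal C(I-O)=O,\qquad \mathcal C'=(O-I)^{-1}=-I-\mathcal C,\qquad \mathcal V^\perp=(I-O)\,\mathcal U^\perp. \tag{2.2}
$$

In particular $\mathcal V=\mathcal Z+\operatorname{span}(\mathcal CU)$. Let $P_0,P_1$ be the projections onto $\mathcal Z^\perp,\mathcal V^\perp$, and set $S=U'P_0U$ and $E=U'P_1U$.

Define $\lambda_j(O,U)$ as the roots of $\det(E-(1-\lambda)S)=0$, in decreasing order. They are the squared cosines of the principal angles between $\mathcal U\ominus\mathcal Z$ and $\mathcal V\ominus\mathcal Z$. If $O=L$ and $U$ holds the demeaned differences, then $\mathcal CU$ holds the demeaned, detrended lagged levels. In that case $\lambda_j(L,U)=\lambda_j^{\rm BG}$.

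The *cyclic model* is

$$
U=\Psi[O]\varepsilon:=\sum_{j\ge0}O^j\varepsilon\Psi_j',
$$

where $\varepsilon$ is an $n\times N$ standard Gaussian matrix. Equivalently,

$$
\varepsilon=U-\sum_iO^iU\Gamma_i'-\mathcal CU\Pi'. \tag{2.3}
$$

We use the following published results.

**Lemma 1.** *Let $O$ be Haar distributed on $-SO(n)$.*

- *(a) Outside an event of probability $O(n^{-m})$ for every $m$, there is an orthogonal $R$ with $\|R'OR-L\|\le n^{-0.9}$.*
- *(b) The antisymmetric matrix $K=(I+O)(I-O)^{-1}$ has density proportional to $\det(I+K)^{-(n-1)}$.*
- *(c) $\det(I-O)$ has the law of $2\prod_{m=2}^n(1-\gamma_m)$. Here the $\gamma_m$ are independent, and $\gamma_m$ is a coordinate of a uniform unit vector in $\mathbb R^m$.*
- *(d) $|\mathbb E\operatorname{tr}O^m|\le1$ for $m\ge1$. A function of $O$ that is $\sqrt n$-Lipschitz in Frobenius norm is sub-Gaussian about its mean, with an absolute constant.*

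Part (a) is eigenangle rigidity (Meckes and Meckes, 2013). For (b) see Hua (1963), for (c) Neretin (2002) and Bourgade et al. (2008), and for (d) Meckes (2019).

Put $\nu=n-kN$. Let $x_1\ge\dots\ge x_{N-r}$ be the squared cosines between a uniform $(N-r)$-dimensional subspace and a fixed $(2N-1)$-dimensional subspace of $\mathbb R^{\nu+2N-1}$. This is a real Jacobi ensemble. Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_1$ point process. Each $\mathfrak a_i$ has a continuous law, and $\mathfrak a_1$ is Tracy–Widom.

**Lemma 2** (Wachter, 1980; Johnstone, 2008; Yang, 2022). *The empirical law of the $x_j$ is asymptotic to $f_q$. The variables $\kappa N^{2/3}(x_i-\lambda_+)$ converge to $(\mathfrak a_i)$ in finite-dimensional distributions. For fixed $\epsilon>0$, w.h.p. every $x_j$ with $j\le N/2$ is within $N^{-2/3+\epsilon}j^{-1/3}$ of the upper $j/N$ quantile of $f_q$.*

## 3 Main results

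### 3.1 Location of Spiked Eigenvalues

Define

$$
s_c=\frac1{\sqrt{2q(q+1)}-q},\qquad
\psi(s)=\begin{cases}\dfrac{s(1+qs)}{(q+2)s-1},&s>s_c,\\[2mm] \lambda_+,&s\le s_c.\end{cases}
$$

The function $\psi$ is continuous, and it increases strictly from $\lambda_+$ to $1$ on $[s_c,1]$.

**Theorem 1.** *Under Assumption 1, for each fixed $i$,*

$$
\lambda_i^{\rm J}-\psi(\rho_i^2)\to0\quad\text{and}\quad\lambda_i^{\rm BG}-\psi(\rho_i^2)\to0\qquad\text{in probability.}
$$

**Remark 1.** The limit depends on $\Pi$, the $\Gamma_i$ and $\Lambda$ only through $\rho_i^2$. For two $N$-vectors with $(q+1)N$ independent observations, the threshold of Bao et al. (2019) is $1/q$. The threshold $s_c$ is larger, by a factor that tends to $1+\sqrt2$ as $q\to\infty$.

### 3.2 Limit Law for the Remaining Eigenvalues

Let $r_+=\#\{i:\rho_i^2>s_c\}$. We exclude the critical case by assuming

$$
|\rho_i^2-s_c|\ge c\qquad(1\le i\le r). \tag{3.1}
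$$

**Theorem 2.** *Under Assumption 1 and (3.1), for each fixed $m$,*

$$
\Big(\kappa N^{2/3}\big(\lambda^{\rm J}_{r_++i}-\lambda_+\big)\Big)_{i\le m}\Rightarrow(\mathfrak a_i)_{i\le m}.
$$

*If $\Pi=0$, the same holds for $\lambda_i^{\rm BG}$.*

**Remark 2.** For $\Pi=0$, condition (3.1) is empty, and the delta method gives

$$
-\kappa(1-\lambda_+)N^{2/3}\sum_{i\le m}\log\frac{1-\lambda_i^{\rm BG}}{1-\lambda_+}\Rightarrow\sum_{i\le m}\mathfrak a_i .
$$

This is the conjecture of Bykhovskaya and Gorin, who proved the case in which all $\Gamma_i$ vanish.

**Remark 3.** We do not treat non-Gaussian innovations or growing ranks. Nor do we derive the fluctuations of outliers or of critical eigenvalues.

### 3.3 Strategy of the proof

We first wrap the data around a cycle. Let $U^\xi$ be the matrix of differences with $\beta'\Delta X_1$ replaced by $\beta'(X_1-X_T)$, after demeaning each column.

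Let $\mathbb P$ be the law of $(\xi_t-\bar\xi)_{t=1}^T$, where $\bar\xi=B(1)^{-1}\mu$. Let $\mathbb P^\circ$ be the law of the solution of $\sum_jB_j\xi_{t-j}=\varepsilon_t$ with indices modulo $T$. Under $\mathbb P^\circ$, the matrix $U^\xi$ follows the cyclic model with $O=L$.

**Proposition 1.** *$\mathbb P$ is contiguous with respect to $\mathbb P^\circ$. Moreover, $\mathbb P-\mathbb P^\circ\to0$ uniformly over events invariant under cyclic time shifts.*

Next we randomize the lag operator. Under $\mathbb Q$, let $O$ have density proportional to

$$
w(O)=|\det(I-O)|^r/|\det\chi(O)|
$$

with respect to Haar measure on $-SO(n)$, and let $U=\Psi[O]\varepsilon$ with $\varepsilon$ independent of $O$.

Let $\vartheta_1\ge\dots\ge\vartheta_r$ be the squared cosines between $\operatorname{span}(P_0\mathcal CU\beta)$ and $\mathcal U\ominus\mathcal Z$. These are the eigenvalues one would compute if $\beta$ were known.

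**Proposition 2.** *Under $\mathbb Q$, the $\lambda_j(O,U)$ are the eigenvalues other than $1$ of $\Theta^{1/2}J\Theta^{1/2}$, for independent symmetric $\nu\times\nu$ matrices $\Theta$ and $J$. The spectrum of $\Theta$ is $\vartheta_1,\dots,\vartheta_r,1,\dots,1$. The matrix $J$ is orthogonally invariant, with spectrum distributed as $x_1,\dots,x_{N-r},1,\dots,1$.*

A Schur complement now reduces the eigenvalue problem to dimension $r$. Call a deterministic sequence $z$ *admissible* in either of two cases:

- $z$ is a constant in $(\lim\lambda_+,1)$ that differs from every $\lim\psi(\rho_i^2)$;
- (3.1) holds and $z=\lambda_++tN^{-2/3}$ for a fixed $t\in\mathbb R$.

**Proposition 3.** *In the cyclic model, the eigenvalues $\lambda_j=\lambda_j(L,U)$ have the limits in Theorem 1 and, under (3.1), those in Theorem 2. For admissible $z$, w.h.p.*

$$
\min_j|z-\lambda_j|\ge n^{-0.7},\qquad \sum_j|z-\lambda_j|^{-1}\le Cn. \tag{3.2}
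$$

Finally, the classical regression differs from the cyclic one by dummies and a trend. All of these are generated by a single impulse series. A second Schur complement compares that series with an extra column of Gaussian noise.

**Proposition 4.** *Under $\mathbb P^\circ$, $\lambda_i^{\rm J}-\lambda_i(L,U^\xi)=o_P(1)$ for fixed $i$. If (3.1) holds and $i>r_+$, the difference is $o_P(N^{-2/3})$.*

## 4 Statistical application: rank selection

Let $t_\delta$ be the upper $\delta$ quantile of $\mathfrak a_1$. Sequential maximum-eigenvalue testing selects

$$
\hat r=\min\{j\ge0:\ \kappa N^{2/3}(\lambda^{\rm J}_{j+1}-\lambda_+)\le t_\delta\}.
$$

**Corollary 1.** *Under Assumption 1 and (3.1), $P(\hat r<r_+)\to0$ and $P(\hat r=r_+)\to1-\delta$.*

*Proof.* By Theorem 1 the statistic diverges for $j<r_+$. By Theorem 2 it converges to $\mathfrak a_1$ for $j=r_+$. ∎

The critical values need no estimate of the short-run dynamics. If every relation is below the threshold, the test of no cointegration has asymptotic power equal to its size.

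For example, take $k=1$ and one AR(1) series with coefficient $\phi$, independent of $N-1$ random walks. Then $\rho_1^2=(1-\phi)/2$, so an outlier appears exactly when $\phi<1-2s_c$. This bound is about $0.14$ for $T=5N$ and $0.55$ for $T=10N$.

## Appendix A. Proof of Proposition 1

The last $N-d$ coordinates are independent of the rest and have the same law under both measures. The likelihood ratio therefore involves only the first $d$.

Under $\mathbb P$, the centered process satisfies $\sum_{j<t}B_j(\xi_{t-j}-\bar\xi)=\varepsilon_t+\eta_t$, where

$$
\eta_t=-\sum_{j\ge t}B_j(\xi_{t-j}-\bar\xi).
$$

The $\eta_t$ are deterministic and vanish for $t>k$. We check that they are bounded.

The matrix $B(1)=[-\Pi\beta,\Gamma(1)\beta_\perp]$ has bounded inverse. Hence Assumption 1(e) bounds $\beta'\mu$ and $\beta'X_{1-i}$, and thus $B_j\xi_{t-j}$ for $j\ge t$. For $\xi^*=(0,\beta_\perp'\mu)$, it also bounds $B_j\xi^*$ for $j\ge1$ and $B(1)\xi^*-\mu$. Therefore $\bar\xi-\xi^*$ is bounded, and so is $B_j\bar\xi$ for $j\ge1$.

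Write $\chi(z)=\prod_l(1-\zeta_lz)$. The map from the process to its innovations has Jacobian $1$ under $\mathbb P$, and $\prod_l|1-\zeta_l^T|\to1$ under $\mathbb P^\circ$. The two maps agree for $t>k$.

Consequently $\ell=d\mathbb P/d\mathbb P^\circ$ is the exponential of a quadratic polynomial with bounded coefficients. It depends only on the values at times $T-k+1,\dots,T,1,\dots,k$, and these values are tight under $\mathbb P$.

Given $\delta>0$, multiply $\ell$ by a smooth compactly supported cutoff in those values. This gives $0\le\ell_\delta\le\ell$ with $\mathbb E^\circ(\ell-\ell_\delta)\le\delta$, where $\ell_\delta$ is bounded and Lipschitz uniformly in $N$. Thus $\mathbb P(\mathcal A)\le\delta+C_\delta\mathbb P^\circ(\mathcal A)$ for every event $\mathcal A$, which proves contiguity.

Let $\bar\ell_\delta$ be the average of $\ell_\delta$ over the $T$ cyclic shifts. Its gradient has squared norm at most $C_\delta/T$. The covariance operator of $\mathbb P^\circ$ is bounded, so the Gaussian Poincaré inequality gives $\operatorname{Var}^\circ(\bar\ell_\delta)\le C_\delta/T$.

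For shift-invariant $\mathcal A$ we have $\mathbb E^\circ[\ell_\delta1_{\mathcal A}]=\mathbb E^\circ[\bar\ell_\delta1_{\mathcal A}]$. Hence

$$
|\mathbb P(\mathcal A)-\mathbb P^\circ(\mathcal A)|\le2\delta+C_\delta T^{-1/2}.\qquad∎
$$

## Appendix B. Proof of Proposition 2

**Step 1: the joint density.** Since $\det\Psi(z)=(1-z)^r/\chi(z)$, the map $\varepsilon\mapsto\Psi[O]\varepsilon$ has Jacobian $w(O)$. This cancels the weight in the definition of $\mathbb Q$. By (2.3), the density of $(O,U)$ with respect to Haar times Lebesgue measure is proportional to

$$
\exp\Big(-\tfrac12\big\|U-\textstyle\sum_iO^iU\Gamma_i'-\mathcal CU\beta\alpha'\big\|_F^2\Big). \tag{B.1}
$$

Fix $U$ of full rank. Then (B.1) depends on $O$ only through $\mathbf Z$ and $\mathcal CU\beta$. It therefore suffices to work under Haar measure, and to construct $J$ independent of a $\sigma$-field that determines $\mathbf Z$, $\mathcal CU\beta$ and $\Theta$.

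**Step 2: removing the lags.** Let $\mathcal H=\operatorname{span}(U,\dots,O^{k-2}U)$, so that $O\mathcal H=\mathcal Z$. Both spaces are zero if $k=1$.

Reveal $OU,\dots,O^{k-1}U$ in turn. This determines $O$ on $\mathcal H$, and $\mathbf U$ has full rank almost surely. Given $\mathbf Z$, the law of the isometry $O:\mathcal H^\perp\to\mathcal Z^\perp$ is invariant under left multiplication by $SO(\mathcal Z^\perp)$.

If $h\in\mathcal H$ and $(I-O)h\perp\mathcal Z$, then $\langle h,Oh\rangle=|h|^2$. This forces $Oh=h$ and so $h=0$. Counting dimensions gives

$$
\mathbb R^n=\mathcal Z^\perp\oplus(I-O)\mathcal H. \tag{B.2}
$$

Let $\hat{\mathcal C}=P_0\mathcal C|_{\mathcal Z^\perp}$. By (2.2), $I+2\hat{\mathcal C}$ is antisymmetric. Hence $\hat O=\hat{\mathcal C}(I+\hat{\mathcal C})^{-1}$ lies in $-SO(\mathcal Z^\perp)$. We claim that $\hat O$ is Haar distributed given $\mathbf Z$.

Take $y\in\mathcal H^\perp$. By (B.2), there is a unique $h\in\mathcal H$ with $(I-O)h+y\perp\mathcal Z$. The linear map $y\mapsto h$ is determined by $\mathbf Z$. The vector $u=(I-O)(h+y)$ lies in $\mathcal Z^\perp$, and

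$$
\hat{\mathcal C}u=Oy,\qquad (I+\hat{\mathcal C})u=P_0(h+y)=:\Xi y .
$$

Thus $\hat O\,\Xi=O|_{\mathcal H^\perp}$, where $\Xi$ is an isometry determined by $\mathbf Z$. Left invariance proves the claim.

Put $\hat{\mathcal U}=\mathcal U\ominus\mathcal Z$. For $u\in\operatorname{span}U$, let $\hat u$ be its first component in (B.2). Since $\mathcal U=\operatorname{span}U\oplus(I-O)\mathcal H$, the map $u\mapsto\hat u$ is a bijection onto $\hat{\mathcal U}$. By (2.2),

$$
P_0\mathcal Cu=\hat{\mathcal C}\hat u,\qquad \langle\mathcal Cu,(I-O)h\rangle=-\langle u,h\rangle\quad(h\in\mathcal H). \tag{B.3}
$$

The first identity shows that $\mathcal V\ominus\mathcal Z=\hat{\mathcal C}\hat{\mathcal U}$. Let $\mathcal B\subset\hat{\mathcal U}$ be the image of $\operatorname{span}(U\beta)$ under $u\mapsto\hat u$. By (B.2) and (B.3), $\mathcal CU\beta$ is determined by $\mathbf Z$ and $\hat{\mathcal C}|_{\mathcal B}$.

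**Step 3: the remaining block.** Split $\mathcal Z^\perp=\hat{\mathcal U}\oplus\mathcal U^\perp$, with dimensions $N$ and $\nu$. In orthonormal bases determined by $\mathbf Z$, write

$$
K=I+2\hat{\mathcal C}=\begin{pmatrix}K_1&-H'\\ H&K_2\end{pmatrix},\qquad Y=H(I-K_1)^{-1}.
$$

Then

$$
2\hat{\mathcal C}|_{\hat{\mathcal U}}=\binom{-I}{Y}(I-K_1). \tag{B.4}
$$

So the $\lambda_j(O,U)$ are the eigenvalues of $(I+Y'Y)^{-1}$. Also

$$
\det(I+K)=\det(I+K_1)\det(I+YY'+\tilde K_2),
$$

where $\tilde K_2$ is $K_2$ plus the antisymmetric part of $H(I+K_1)^{-1}H'$.

Apply Lemma 1(b) in dimension $N+\nu$. Integrate out $\tilde K_2$ by substituting $\tilde K_2=(I+YY')^{1/2}K_3(I+YY')^{1/2}$, which has Jacobian $\det(I+YY')^{(\nu-1)/2}$. The Jacobian of $H\mapsto Y$ depends only on $K_1$. It follows that $Y$ is independent of $(\mathbf Z,K_1)$, with density proportional to

$$
\det(I+YY')^{-(\nu+2N-1)/2}. \tag{B.5}
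$$

This density is invariant under rotations on either side. Given $(\mathbf Z,K_1)$, we may therefore choose the basis of $\hat{\mathcal U}$ so that its first $r$ vectors span $(I-K_1)\mathcal B$. Write $Y=[Y_1,Y_2]$ accordingly.

By (B.4), the variables $(\mathbf Z,K_1,Y_1)$ determine $\mathcal CU\beta$, and the $\vartheta_i$ are the eigenvalues of $(I+Y_1'Y_1)^{-1}$. Set

$$
\Theta=(I+Y_1Y_1')^{-1},\qquad \tilde Y=\Theta^{1/2}Y_2,\qquad J=(I+\tilde Y\tilde Y')^{-1}.
$$

Then $(I+YY')^{-1}=\Theta^{1/2}J\Theta^{1/2}$, and (B.5) factorizes. Hence $\tilde Y$ is independent of $(\mathbf Z,K_1,Y_1)$, with density of the form (B.5) on $\nu\times(N-r)$ matrices.

In particular $J$ is orthogonally invariant. The matrix $(I+\tilde Y'\tilde Y)^{-1}$ has the matrix Beta law with parameters $(2N-1)/2$ and $\nu/2$, whose eigenvalues are distributed as the $x_j$. ∎

## Appendix C. Proof of Proposition 3

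Call $(O,U)$ *regular* if the singular values of $\mathbf U/\sqrt n$ lie in $[c,C]$ and $|(I-O)v|\ge c|v|$ for all $v\in\mathcal U^\perp$.

**Lemma 3.** *If $(O,U)$ is regular, then $\|P_1\mathcal C\|\le C$. If also $\eta=\|\tilde O-O\|+\|\tilde U-U\|/\sqrt n$ is small enough, then*

$$
\max_j|\lambda_j(\tilde O,\tilde U)-\lambda_j(O,U)|\le C\eta .
$$

*Proof.* By (2.2), $\mathcal C'$ maps $(I-O)v\in\mathcal V^\perp$ to $-v$. This gives the first claim.

Among matrices of fixed rank with nonzero singular values in $[c,C]$, the projection onto the range is a Lipschitz function of the matrix. Apply this to $\mathbf U/\sqrt n$, to $\mathbf Z/\sqrt n$ and to $(I-O)P_{\mathcal U^\perp}$. The projections onto $\mathcal U$, $\mathcal Z$ and $\mathcal V$ each change by $O(\eta)$, and Weyl's inequality finishes the proof. ∎

**Lemma 4.** *In the cyclic model with $O=L$:*

- *(a) w.h.p. $(L,U)$ is regular, and the singular values of $[\mathbf U,\mathcal CU\beta]/\sqrt n$ lie in $[c,C]$;*
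- *(b) $1-\vartheta_i=\frac q{q+1}(1-\rho_i^2)+o_P(1)$;*
- *(c) $n^{-1}\operatorname{tr}(L^mP_{\mathcal U^\perp})=o_P(1)$ for fixed $m\ne0$.*

*Proof.* Let $W$ be the last $N'=N-d$ columns of $U$. It is a standard Gaussian matrix, so w.h.p. its singular values are of order $\sqrt n$.

*The noise columns.* First take $O$ Haar and independent of $W$. Let $\mathcal W_j=\operatorname{span}(W,\dots,O^{j-1}W)$, and let $F_j$ be an orthonormal basis of $\mathcal W_j\ominus\mathcal W_{j-1}$.

Given $W$ and $O|_{\mathcal W_{j-1}}$, the matrix $OF_j$ is a uniform frame in $(O\mathcal W_{j-1})^\perp$. For $j<k$, this space contains $\mathcal W_j^\perp$, whose dimension is at least $(1+c)N'$. Writing the frame as $G(G'G)^{-1/2}$ with $G$ Gaussian shows that w.h.p. the smallest singular value of $P_{\mathcal W_j^\perp}OF_j$ is at least $c$.

By induction, the $k$ diagonal blocks in the QR decomposition of $[W,\dots,O^{k-1}W]/\sqrt n$ have bounded inverses. All its blocks are bounded, so its singular values lie in $[c,C]$. Lemma 1(a) and rotation invariance of $W$ give the same conclusion for $L$.

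*Traces.* For $\mathcal I\subset\{0,\dots,k-1\}$, let $P_{\mathcal I}$ project onto the complement of $\operatorname{span}\{L^iW:i\in\mathcal I\}$. By the preceding bound, w.h.p. $P_{\mathcal I}$ is approximated in norm, to any fixed accuracy, by a fixed polynomial in $\sum_{i\in\mathcal I}L^i(WW'/n)L^{-i}$.

Multiplying this polynomial by $L^m$ gives words of total degree $m$ in $L$. The matrices $L$ and $WW'/n$ are asymptotically free, and $L$ converges to a Haar unitary $u$ (Voiculescu, 1991; Mingo and Speicher, 2017). The limiting joint law is invariant under $u\mapsto e^{i\theta}u$, so these words have limiting trace zero when $m\ne0$. Hence

$$
n^{-1}\operatorname{tr}(L^mP_{\mathcal I})=(1-|\mathcal I|N/n)\,1_{m=0}+o_P(1). \tag{C.1}
$$

The other columns change the projection by bounded rank, which proves (c).

*The signal columns.* Let $\mathbf X$ collect the remaining $kd$ columns of $\mathbf U$ and the $r$ columns of $\mathcal CU\beta$. They are geometrically decaying filters of $d$ Gaussian columns independent of $W$. Given $W$, each entry of $\mathbf X'P_{\mathcal I}\mathbf X/n$ has variance $O(1/n)$. By (C.1),

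$$
\mathbf X'P_{\mathcal I}\mathbf X/n=(1-|\mathcal I|N/n)\,\Omega+o_P(1), \tag{C.2}
$$

where $\Omega$ is the stationary covariance matrix of the corresponding variables.

The limit of $\Omega$ is nonsingular. Indeed, a combination with zero variance would give a polynomial row $p(z)=\sum_ia_i'z^i(1-z)+b'\beta'z$ with $p(z)A(z)^{-1}=0$. Then $p=0$. Setting $z=1$ gives $b=0$, and then every $a_i=0$.

Taking $\mathcal I=\{0,\dots,k-1\}$ in (C.2) gives the singular value bounds in (a).

The $1-\vartheta_i$ are the eigenvalues of the residual Gram matrix of $\mathcal CU\beta$ given $\mathcal U$, relative to the one given $\mathcal Z$. Project out the noise columns first, and use (C.2) with $|\mathcal I|=k$ and $|\mathcal I|=k-1$. The ratio of the two scalar factors is $q/(q+1)+o(1)$, which proves (b).

*Low frequencies.* Choose a constant $\delta>0$ so that the spectral subspace $\mathcal E$ of $L$ on which $|1-L|\le\delta$ has dimension at most $N'/2$. W.h.p. $|W'v|\ge c\sqrt n|v|$ on $\mathcal E$.

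If $W'v=0$, it follows that $|P_{\mathcal E}v|\le C|P_{\mathcal E^\perp}v|$. Therefore $|(I-L)v|\ge\delta|P_{\mathcal E^\perp}v|\ge c|v|$, which completes (a). ∎

**Lemma 5.** *Lemma 1(a) also holds under $\mathbb Q$.*

*Proof.* We have $\log|\det\chi(O)|=\sum_{m\ge1}c_m\operatorname{tr}O^m$ with geometrically decaying $c_m$. By Lemma 1(d), this variable has bounded mean and bounded exponential moments of each fixed order under Haar measure.

In Lemma 1(c), $\mathbb E(1-\gamma_m)^{4r}=1+O(1/m)$ and $\mathbb E\log(1-\gamma_m)=O(1/m)$. Thus $\mathbb Ew^2\le n^C$, and Jensen's inequality gives $\mathbb Ew\ge n^{-C}$. By Cauchy–Schwarz, an event of Haar probability $p$ has $\mathbb Q$-probability at most $n^Cp^{1/2}$. ∎

*Proof of Proposition 3.* Replacing $(O,\varepsilon)$ by $(R'OR,R'\varepsilon)$ changes neither the eigenvalues nor the law of $\varepsilon$. Lemmas 3 to 5 therefore couple the model under $\mathbb Q$ with the model for $L$ so that, w.h.p., all eigenvalues differ by $O(n^{-0.9})$. They also show that Lemma 4(b) holds under $\mathbb Q$. We may thus use Proposition 2.

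Write $\Theta=I-FDF'$, where $D=\operatorname{diag}(1-\vartheta_i)$. In an eigenbasis of $J$, we may take $F$ to be a uniform $\nu\times r$ frame independent of both spectra. Define

$$
M(z)=D^{-1}-F'J(J-z)^{-1}F .
$$

Compute the inertia of

$$
\begin{pmatrix}J-z&J^{1/2}F\\F'J^{1/2}&D^{-1}\end{pmatrix}
$$

from each of its two Schur complements. After discarding the unit eigenvalues, we obtain, for $z\in(0,1)$ outside the spectrum of $J$,

$$
\#\{j:\lambda_j>z\}=\#\{j:x_j>z\}+n_+(M(z)). \tag{C.3}
$$

In particular $\lambda_{j+r}\le x_j\le\lambda_j$.

Let $z$ be admissible. The Airy limit in Lemma 2 has no fixed atoms, so w.h.p. $\min_j|z-x_j|\ge n^{-0.7}$. Rigidity gives $z-x_j\ge c(j/N)^{2/3}$ for $j>n^{0.1}$. Hence the $x_j$ satisfy (3.2), and

$$
N^{-1}\sum_{j\le\delta N}|z-x_j|^{-1}\le C\delta^{1/3}+o(1). \tag{C.4}
$$

For any matrix $H$ independent of the uniform frame $F$, we have $F'HF=\nu^{-1}(\operatorname{tr}H)I+O_P(\|H\|_F/\nu)$. For $H=J(J-z)^{-1}$, (3.2) gives $\|H\|_F^2\le Cn^{1.7}$. Together with Lemma 2 and (C.4), this yields

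$$
M(z)=D^{-1}-h(z_*)I+o_P(1),
$$

where $z_*=\max(z,\lambda_+)$ and

$$
qh(z)=\frac{q-1}{1-z}-\int\frac{x\,f_q(x)}{z-x}\,dx .
$$

The implicit equation for the $i$th spike is therefore $(1-\vartheta_i)h(z)=1$.

It can be solved explicitly. For $z\in[\lambda_+,1)$, put

$$
\varrho(z)=(q+2)\sqrt{(z-\lambda_+)(z-\lambda_-)}=\sqrt{(q+2)^2z^2-2(3q+2)z+1}.
$$

The Stieltjes transform of the Wachter law is

$$
\int\frac{f_q(x)}{z-x}\,dx=\frac{qz-1-\varrho(z)}{2z(1-z)}.
$$

Using $(2q+1-(q+2)z)^2-\varrho(z)^2=4q(q+1)(1-z)$, we find

$$
qh(z)=\frac{2q+1-(q+2)z+\varrho(z)}{2(1-z)}=\frac{q+1}{1-s(z)},\qquad s(z)=\frac{(q+2)z-1+\varrho(z)}{2q}.
$$

The function $s$ increases from $s_c$ to $1$ on $[\lambda_+,1]$, and it solves $qs^2+(1-(q+2)z)s+z=0$. It is thus the inverse of $\psi$ on $[s_c,1]$. By Lemma 4(b), w.h.p.

$$
n_+(M(z))=\#\{i:\rho_i^2>s(z_*)\}.
$$

For constant $z$, equation (C.3) and the bound $\lambda_i\ge x_i$ give the limits in Theorem 1. For $z=\lambda_++tN^{-2/3}$, equation (C.3) becomes $\#\{\lambda_j>z\}=r_++\#\{x_j>z\}$ w.h.p. Using finitely many values of $t$ and Lemma 2 gives the limit in Theorem 2. Both conclusions survive the coupling error $O(n^{-0.9})$.

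The first bound in (3.2) follows from these limits. For the second, apply the first to the indices $j\le n^{0.1}$, and use $\lambda_j\le x_{j-r}+O(n^{-0.9})$ for the rest. ∎

## Appendix D. Proofs of Proposition 4 and Theorems 1 and 2

*Proof of Proposition 4.* Write $U=U^\xi$ and $\lambda_j=\lambda_j(L,U)$. For $y\in\mathbb R^n$, put

$$
\mathbf y=[y,Ly,\dots,L^{k-1}y],\qquad \lambda_j^y=\lambda_j(L,[U,y]).
$$

**Step 1: the boundary as an extra series.** Let $e$ be $\sqrt T$ times the demeaned indicator of $t=1$. Dropping the observations $1,\dots,k$ is equivalent to adding the columns of $\mathbf e$ as regressors.

On $t\ge2$, the vector $\mathcal Ce$ is a linear trend, and $\mathcal CU$ equals the lagged levels up to a trend and a constant. So the $\lambda_j^{\rm J}$ solve $\det(E^{\rm J}-(1-\lambda)S^{\rm J})=0$. Here $S^{\rm J}$ and $E^{\rm J}$ are the residual Gram matrices of $U$ given, respectively,

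$$
\mathcal Z+\operatorname{span}(\mathbf e)\qquad\text{and}\qquad\mathcal V+\operatorname{span}(\mathbf e,\mathcal Ce).
$$

Let $R$ rotate the Fourier planes of $L$ by independent uniform angles, with a random sign on the eigenline for $-1$ if there is one. Then $R$ commutes with $L$ and preserves the law of $U$. So $\lambda^e$ has the same law as $\lambda^{\bar e}$, where $\bar e=Re$ is independent of $U$.

Let $g$ be an independent standard Gaussian vector. Both $\bar e$ and $g$ consist of independent centered blocks of size at most two, with identity covariance and bounded fourth moments. Hence, for $y\in\{\bar e,g\}$ and any matrix $G$ determined by $U$,

$$
\mathbb E[y'Gy\mid U]=\operatorname{tr}G,\qquad \operatorname{Var}(y'Gy\mid U)\le C\|G\|_F^2. \tag{D.1}
$$

With Lemma 4(c), this shows that w.h.p. $\mathbf y'P_{\mathcal U^\perp}\mathbf y\succeq cnI$ for $y=\bar e$ and $y=g$. The same then holds for $y=e$.

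**Step 2: two bounds.** We claim that

$$
\lambda_i-O_P(1/n)\le\lambda_i^{\rm J}\le\lambda_i^e. \tag{D.2}
$$

For the lower bound, note that $E^{\rm J}\preceq E$ and

$$
S-S^{\rm J}=U'P_0\mathbf e(\mathbf e'P_0\mathbf e)^{-1}\mathbf e'P_0U .
$$

Let $a$ range over the span of the eigenvectors of $(E,S)$ belonging to $\lambda_1,\dots,\lambda_i$. Let $P$ project onto the corresponding vectors $v=P_0Ua$. By cyclic stationarity, $\mathbb EP_{tt}=i/T$. Therefore, uniformly in $a$,

$$
a'(S-S^{\rm J})a\le C\sum_{t\le k}v_t^2\le C|v|^2\sum_{t\le k}P_{tt}=O_P(1/n)\,a'Sa .
$$

The min–max principle gives the lower bound.

For the upper bound, let $(E_+,S_+)$ be the matrices for $[U,e]$. Let $\tau(a)$, linear in $a$, be the coefficient of $e$ in the regression of $Ua$ that defines $E^{\rm J}$. Put $\tilde a=(a,-\tau(a))$. Then

$$
\tilde a'E_+\tilde a=a'E^{\rm J}a,\qquad \tilde a'S_+\tilde a\ge a'S^{\rm J}a.
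$$

The min–max principle now gives $\lambda_i^{\rm J}\le\lambda_i^e$.

**Step 3: a Schur complement for the extra series.** Fix an admissible $z$. Consider the quadratic form

$$
Q(a,b_1,b_0)=\frac1n\Big(|Ua-\mathbf Vb_1|^2-(1-z)|Ua-\mathbf Zb_0|^2\Big).
$$

Let $a_j$ be eigenvectors of $(E,S)$ with $a_i'Sa_j=n1_{i=j}$. Let $w_j$ consist of $a_j$ and the regression coefficients of $Ua_j$ on $\mathbf V$ and on $\mathbf Z$. Completing squares gives

$$
n_-(Q)=(k-1)N+\#\{j:\lambda_j>z\}, \tag{D.3}
$$

$$
Q^{-1}=\operatorname{diag}\Big(0,\ n(\mathbf V'\mathbf V)^{-1},\ -\tfrac n{1-z}(\mathbf Z'\mathbf Z)^{-1}\Big)+\sum_j\frac{w_jw_j'}{z-\lambda_j}. \tag{D.4}
$$

For a regular pair, the first term in (D.4) is bounded and $|w_j|\le C$. Here we use $\|\mathcal C^{-1}\|\le2$ to bound the singular values of $\mathbf V$ from below.

The form $Q_y$ for the data $[U,y]$ has $2k$ further coordinates. Let $M_y$ be the $2k\times2k$ Schur complement of $Q$ in $Q_y$. Then $n_-(Q_y)=n_-(Q)+n_-(M_y)$.

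For new coordinates $v=(a_+,b_{1+},b_{0+})$, put

$$
p_1=P_1(ya_+-\mathcal C\mathbf yb_{1+}),\qquad p_0=P_0\big(ya_+-[Ly,\dots,L^{k-1}y]b_{0+}\big).
$$

Eliminating first $b_1,b_0$ and then $a$ gives

$$
n\,v'M_yv=|p_1|^2-(1-z)|p_0|^2-\sum_j\frac{\langle Ua_j,\ p_1-(1-z)p_0\rangle^2}{n(z-\lambda_j)} .
$$

By Lemmas 3 and 4, w.h.p. both $P_1\mathcal C$ and the matrix with columns $Ua_j/\sqrt n$ have bounded norm. Each entry of $M_y$ is therefore $y'Gy/n$ for a matrix $G$ determined by $U$. By (3.2), w.h.p.

$$
\|G\|_F^2\le Cn+C\sum_j|z-\lambda_j|^{-2}\le Cn^{1.7}.
$$

It follows from (D.1) that

$$
\|M_{\bar e}-M_g\|=O_P(n^{-0.15}). \tag{D.5}
$$

**Step 4: $M_g$ is far from singular.** The matrix $[U,g]$ follows the cyclic model in dimension $N+1$, with the same $\rho_i$. Its edge differs from $\lambda_+$ by $O(1/N)$. Lemma 4 and Proposition 3 therefore apply to it at $z$.

The matrix $M_g^{-1}$ is the block of $Q_g^{-1}$ that belongs to the column $g$. Write $w_j^{(l)}$ for the coordinates of $w_j$ that belong to column $l$ in this enlarged model. By (D.4), w.h.p.

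$$
\|M_g^{-1}\|\le C+\Upsilon_{N+1},\qquad \Upsilon_l=\sum_j\frac{|w_j^{(l)}|^2}{|z-\lambda_j^g|}.
$$

Consider the event that the enlarged pair is regular and satisfies (3.2). On this event $\sum_l\Upsilon_l\le Cn$. The event is invariant under permutations of the $N+1-d$ noise columns, and these columns are exchangeable. Hence $\Upsilon_{N+1}$ has bounded expectation on the event, and $\|M_g^{-1}\|=O_P(1)$.

Together with (D.5), this shows that w.h.p. $M_{\bar e}$ and $M_g$ have the same inertia. By (D.3), w.h.p.

$$
\#\{j:\lambda_j^{\bar e}>z\}=\#\{j:\lambda_j^g>z\}.
$$

**Step 5: conclusion.** The last equality holds for every admissible $z$. With Proposition 3 and (D.2), it gives $\lambda_i^{\rm J}-\lambda_i=o_P(1)$.

Under (3.1) and for $i>r_+$, it also shows that $N^{2/3}(\lambda_i^e-\lambda_+)$ and $N^{2/3}(\lambda_i-\lambda_+)$ have the same limit law. By (D.2) they are ordered up to $o_P(1)$. Comparing the expectations of their arctangents, and using tightness, shows that their difference is $o_P(1)$. Applying (D.2) once more finishes the proof. ∎

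*Proof of Theorems 1 and 2.* The eigenvalues $\lambda_i(L,U^\xi)$ are invariant under cyclic shifts of $\xi$. By Proposition 1, their limits in Proposition 3 also hold under $\mathbb P$. Contiguity transfers Proposition 4 to $\mathbb P$. This proves both theorems for $\lambda_i^{\rm J}$.

If $\Pi=0$, then $U^\xi$ is the matrix of demeaned differences, so $\lambda_i^{\rm BG}=\lambda_i(L,U^\xi)$. This proves the last assertion of Theorem 2.

In general, the two matrices differ before demeaning by the single row $\beta\beta'(X_T-X_0)$, which is $O_P(1)$ by Appendix A. The pair $(L,U^\xi)$ is regular w.h.p., by Lemma 4 and contiguity. Lemma 3 then gives $\lambda_i^{\rm BG}-\lambda_i(L,U^\xi)=O_P(n^{-1/2})$, which completes the proof of Theorem 1. ∎
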